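\documentclass[11pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{argmin}

\title{Classical Solutions to the Nash System of Controls}
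\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $N$-player games of which mean field games of controls are the formal limit. The controls are unbounded, and the cost of each player depends on the controls of the others.

We prove that the Nash system has a classical solution for every $N$, in every dimension and without monotonicity. The Hamiltonians grow at most quadratically, the total cost is coercive, and each player can keep her own cost bounded, up to a small fraction of the energy of the others. The admissible fraction does not depend on $N$. The main step is a H\"older estimate. It also shows that a diagonal parabolic system with quadratic growth is globally solvable as soon as it obeys the maximum principle in a positively spanning set of directions. Existence can fail for every superquadratic exponent, and also when the fraction above is large.

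We then obtain quantitative estimates for the mean field limit, and treat models of competition, price impact, flocking and crowd motion.
\end{abstract}

\section{Introduction}

Mean field games were proposed by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC} to describe the Nash equilibria of differential games with many players. In a mean field game of controls (MFGC), the running cost $L(x,a,\mu)$ of an agent with state $x\in\TT^d$ and control $a\in\RR^d$ depends on the joint law $\mu$ of states and controls in the population. With $H(x,p,\mu)=\sup_a\{-a\cdot p-L(x,a,\mu)\}$, an equilibrium is a solution of
\begin{equation}\label{eq:MFGC}
\left\{
\begin{aligned}
&-\partial_tu-\nu\Delta u+H(x,\nabla u,\mu_t)=0,\qquad u(T)=g(\cdot,m_T),\\
&\partial_tm-\nu\Delta m-\divo\big(H_p(x,\nabla u,\mu_t)\,m\big)=0,\qquad m|_{t=0}=m_0,\\
&\mu_t=\big(I_d,-H_p(\cdot,\nabla u(t,\cdot),\mu_t)\big)\#m_t .
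\end{aligned}
\right.
\end{equation}
Kobeissi \cite{K} constructed classical solutions of \eqref{eq:MFGC} for non-monotone costs and for Hamiltonians growing like $|p|^q$, $q>1$. His examples come from oligopoly, trading, flocking and crowd motion.

System \eqref{eq:MFGC} is meant to approximate the following game. Player $i\in\{1,\dots,N\}$ observes all the states $X=(X^1,\dots,X^N)$. She controls $dX^i_t=\alpha^i_t\,dt+\sqrt{2\nu}\,dW^i_t$, where the Brownian motions are independent, and she minimizes
\[
\EE\Big[\int_0^TL^i(X_t,\alpha_t)\,dt+g^i(X_T)\Big].
\]
The costs which correspond to \eqref{eq:MFGC} are
\begin{equation}\label{eq:sym}
L^i(x,\alpha)=L(x^i,\alpha^i,\mu^{i}),\qquad g^i(x)=g(x^i,m^{i}),\qquad \mu^{i}=\frac1{N-1}\sum_{j\ne i}\delta_{(x^j,\alpha^j)},
\end{equation}
where $m^i$ is the first marginal of $\mu^i$. The value functions should solve the \emph{Nash system of controls}
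\begin{subequations}\label{eq:Nash}
\begin{align}
&-\partial_tv^i-\nu\Delta v^i-\sum_{j=1}^N\alpha^j\cdot\nabla_jv^i=L^i(x,\alpha)&&\text{in }(0,T)\times\TT^{Nd},\\
&\alpha^i\in\argmin_{a\in\RR^d}\big\{a\cdot\nabla_iv^i+L^i(x,a,\alpha^{-i})\big\}&&\text{in }[0,T]\times\TT^{Nd},\label{eq:static}\\
&v^i(T)=g^i&&\text{in }\TT^{Nd}.
\end{align}
\end{subequations}
Here $\nabla_j$ is the gradient in $x^j$, and $(a,\alpha^{-i})$ is $\alpha$ with $\alpha^i$ replaced by $a$. As far as we know, classical solvability of \eqref{eq:Nash} for given $N$ and $T$ was open even for the Bertrand--Cournot model, the first example of \cite{K}. The fixed point relation \eqref{eq:static} can be handled as in \cite{K}, but there are two further difficulties.
\begin{enumerate}[label={\bf\arabic*)}]
\item\label{pb:reg} For $q=2$, \eqref{eq:Nash} is a parabolic \emph{system} with critical growth in the gradient. Bounded solutions of such systems may become singular in finite time \cite{CDY}. The usual way to exclude this is the triangular structure of Bensoussan and Frehse \cite{BF02}, and interactions through the controls destroy it (Remark \ref{rem:noBF}).
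\item\label{pb:N} To be of use for \eqref{eq:MFGC}, the assumptions and the bounds must not deteriorate as $N\to\infty$. Yet parabolic estimates depend on the dimension $Nd$, and all the players react when one of them deviates.
\end{enumerate}

We address both through two properties of the game. Suppose first that each player has an \emph{outside option}, that is, a control which keeps her running cost bounded from above whatever the others do. A producer, for instance, may stop producing. Then $v^i$ is a subsolution of a linear equation. Suppose next that the total cost $\sum_iL^i$ is bounded from below. Then $-\sum_iv^i$ is a subsolution of another linear equation. These $N+1$ subsolutions add up to zero, so they cannot all be close to their maxima at the same point. Hence one of the maxima drops when we pass to a smaller cylinder, and this gives H\"older continuity. The drifts of the linear equations are all different and have no a priori bound, but their energies can be bounded, and this is enough.

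The argument applies to general diagonal systems (Theorem \ref{thm:general}). For \eqref{eq:Nash} we take it further, and let the outside option cost a fraction $\lambda$ of the mean energy of the other players, as it does in flocking and crowd motion. There is then no maximum principle. We still obtain existence for $\lambda$ below a threshold which depends neither on $N$ nor on $d$ (Theorem \ref{thm:Nash}).

\subsection*{Related literature}

For existence in \eqref{eq:MFGC} we refer to \cite{GV,CL,K,K2,HS}. Without interactions through controls, the Nash system and its limit are studied in \cite{CDLL,La}. For MFGCs, Djete \cite{Dj} describes the limits of approximate equilibria for a compact control set. Jackson and M\'esz\'aros prove quantitative convergence under displacement monotonicity \cite{JM1}, and they solve the master equation for monotone data or short horizons \cite{JM2}. Distributed equilibria are treated in \cite{LM}.

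Bellman systems with quadratic growth were studied by Bensoussan and Frehse \cite{BF00,BF02}. Xing and \v Zitkovi\'c \cite{XZ} and Jackson \cite{Ja} extended this theory in connection with backward SDEs. Their structural existence theorems use a one-sided condition to bound the solution, and a two-sided triangular condition to prove its regularity. Theorem \ref{thm:general} shows that the second condition can be dropped. One-sided conditions on the Hamiltonians and on their sum appear in \cite{BFV}, where regularity is proved mainly in two space dimensions, and in \cite{BBF12}, where weak solutions are constructed. The work closest to Theorem \ref{thm:general} is that of Beck, Bul\'i\v cek and Frehse \cite{BBF15}. They prove regularity in all dimensions under conditions of this kind for \emph{stationary} systems, by blow-up and Liouville theorems. We know of no corresponding result for time-dependent systems, and of no result like Theorem \ref{thm:Nash} for $\lambda>0$.

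Several of our tools are borrowed. Shrinking the range of a solution by the weak Harnack inequality is an idea of Caffarelli \cite{Caf}. The Krylov--Safonov estimate is combined with a Girsanov transform in \cite{Del,Ja}. The iterated exponentials of Lemma \ref{lem:general} are a one-sided version of those in \cite{BF02}. The weighted empirical measures of paragraph \ref{subsec:limit} are due to Lacker \cite{La}.

\subsection*{Organization of the paper}

The assumptions and results are stated in Section \ref{sec:not}. Section \ref{sec:osc} contains the oscillation estimate which addresses difficulty \ref{pb:reg}. Section \ref{sec:apriori} derives the a priori estimates and addresses difficulty \ref{pb:N}. The main results are proved in Section \ref{sec:proofs} and applied in Section \ref{sec:appli}.

\section{Notations and assumptions}\label{sec:not}

\subsection{Notations and definitions}

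We fix $T,\nu>0$ and $q\in(1,\infty)$, and we set $q'=q/(q-1)$. For $\alpha\in(\RR^d)^N$ with $N\ge2$, and for a probability measure $\mu$ on $\TT^d\times\RR^d$, let
\[
\Lambda(\alpha)^{q'}=\frac1N\sum_j|\alpha^j|^{q'},\qquad
\Lambda_i(\alpha)^{q'}=\frac1{N-1}\sum_{j\ne i}|\alpha^j|^{q'},\qquad
\Lambda(\mu)^{q'}=\int|a|^{q'}d\mu(x,a).
\]
Then $\Lambda_i^{q'}\le2\Lambda^{q'}$ and $\frac1N\sum_i\Lambda_i^{q'}=\Lambda^{q'}$.

We regard \eqref{eq:Nash} as a special case of the diagonal system
\begin{equation}\label{eq:sys}
-\partial_tv^i-\cA v^i=f^i(t,x,v,\nabla v)\ \text{ in }(0,T)\times\RR^n,\qquad v^i(T)=g^i,\qquad 1\le i\le N,
\end{equation}
where $\cA=\frac12\tr(\sigma\sigma^\top(t,x)D^2)$. The arguments of $f$ are written $(t,x,y,z)$, with $y\in\RR^N$ and $z=(z^1,\dots,z^N)\in(\RR^n)^N$. For $\ell\in\RR^N$ we set $\ell\cdot z=\sum_i\ell^iz^i\in\RR^n$. The Nash system corresponds to $n=Nd$, $\sigma=\sqrt{2\nu}\,I_n$ and
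\begin{equation}\label{eq:f}
f^i=\hat\alpha\cdot z^i+L^i(x,\hat\alpha),\qquad \hat\alpha=\hat\alpha(x,z^1_1,\dots,z^N_N).
\end{equation}
Here $z^i_j\in\RR^d$ is the $j$-th block of $z^i$, and $\hat\alpha$ is the solution of \eqref{eq:static} given by \ref{FP} below.

\begin{definition}
A solution of \eqref{eq:sys} is a function $v\in C^{1,2}([0,T]\times\RR^n;\RR^N)$, bounded together with $\partial_tv$, $\nabla v$ and $D^2v$, which satisfies \eqref{eq:sys} pointwise. A solution of \eqref{eq:Nash} is a periodic solution of \eqref{eq:sys}--\eqref{eq:f}.
\end{definition}

A closed-loop strategy is a bounded, progressively measurable function of the path of $X$. No bound is prescribed in advance. A profile of such strategies defines the law of $X$ through Girsanov's theorem. It is a Nash equilibrium if no player can lower her cost by changing her own strategy.

For $M>0$, let $\chi_M(y,z)\in[0,1]$ be smooth, compactly supported and equal to $1$ when $|y|+|z|\le M$. We use the approximating system
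\begin{equation}\label{eq:sysM}
-\partial_tv^i-\cA v^i=\chi_M(v,\nabla v)\,f^i(t,x,v,\nabla v),\qquad v^i(T)=g^i.
\end{equation}
The cut-off is the same in all the equations, so it preserves the structure that we need.

\subsection{Assumptions}

Let $C_0\ge1$ and $\beta_0\in(0,1)$. We begin with the regularity of the costs and the fixed point relation.
\begin{enumerate}[label={\bf A\arabic*}]
\item\label{A1} $L^i$ is locally $\beta_0$-H\"older continuous, and $|L^i(x,\alpha)|\le C_0\big(1+|\alpha^i|^{q'}+\Lambda_i(\alpha)^{q'}\big)$.
\item\label{A2} $g^i\in C^{2+\beta_0}(\TT^{Nd})$ and $|g^i|\le C_0$.
\end{enumerate}
\begin{enumerate}[label={\bf FP}]
\item\label{FP} There is a locally H\"older map $\hat\alpha:\TT^{Nd}\times(\RR^d)^N\to(\RR^d)^N$ such that $\hat\alpha^i(x,p)$ minimizes $a\mapsto a\cdot p^i+L^i(x,a,\hat\alpha^{-i}(x,p))$ for each $i$. It satisfies $|\hat\alpha(x,p)|\le C(1+|p|^{q-1})$ for some $C$, which may depend on $N$.
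\end{enumerate}
Assumption \ref{FP} follows from a contraction condition like that of \cite{K}. Indeed, suppose that the best reply $a^i(x,p^i,\alpha^{-i})$ is locally H\"older, that $|a^i(x,p^i,0)|\le C(1+|p^i|^{q-1})$, and that $a^i$ is $\lambda_0$-Lipschitz in $\alpha^{-i}$ for the norm $\max_j|\alpha^j|$, with $\lambda_0<1$. Then Banach's theorem gives $\hat\alpha$, which inherits the growth and the regularity of the best replies, with a factor $(1-\lambda_0)^{-1}$.

The structural assumptions involve a parameter $\lambda\in[0,1]$.
\begin{enumerate}[label={\bf B\arabic*}]
\item\label{B1} $\min_aL^i(x,a,\alpha^{-i})\le C_0+\lambda\Lambda_i(\alpha)^{q'}$.
\item\label{B2} $L^i(x,\alpha)\ge C_0^{-1}|\alpha^i|^{q'}-C_0\big(1+\Lambda_i(\alpha)^{q'}\big)$.
\item\label{B3} $\frac1N\sum_iL^i(x,\alpha)\ge C_0^{-1}\Lambda(\alpha)^{q'}-C_0$.
\end{enumerate}
Assumption \ref{B1} is the outside option. For the costs \eqref{eq:sym} it reads $H(x,0,\mu)\ge-C_0-\lambda\Lambda(\mu)^{q'}$, which is one half of the bound on $H(x,0,\mu)$ assumed in \cite{K}. We do not assume symmetry, convexity or monotonicity.

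For the general system \eqref{eq:sys} we use the following assumptions, where $C_R$ is a constant depending on $R>0$.
\begin{enumerate}[label={\bf S\arabic*}]
\item\label{S1} $\sigma$ is Lipschitz continuous, and $\sigma$ and $\sigma^{-1}$ are bounded. The functions $g^i$ have finite $C^{2+\beta_0}(\RR^n)$-norms.
\item\label{S2} For every $R$, $f$ is H\"older continuous on $[0,T]\times\RR^n\times\{|y|+|z|\le R\}$, and $|f|\le C_R(1+|z|^2)$ when $|y|\le R$.
\item\label{S3} There are vectors $\ell_1,\dots,\ell_K$ which span $\RR^N$ and add up to zero, such that for all $k$ and $R$,
\[
\ell_k\cdot f(t,x,y,z)\le C_0(1+|y|)+C_R\,|\ell_k\cdot z|\,(1+|z|)\qquad\text{when }|y|\le R.
\]
\end{enumerate}
Any finite family which positively spans $\RR^N$ adds up to zero after multiplication by positive constants. Suppose that $|\partial_zf|\le C_R(1+|z|)$ for $|y|\le R$. Then the inequality in \ref{S3} only asks that $\ell_k\cdot f\le C_0(1+|y|)$ whenever $\ell_k\cdot z=0$. This is the usual condition for the maximum principle to apply to $\ell_k\cdot v$.

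The last assumption is only needed for the limit $N\to\infty$.
\begin{enumerate}[label={\bf T}]
\item\label{T} The costs are given by \eqref{eq:sym}. With $\Theta=(1+|a|+|a'|+\Lambda(\mu))^{q'}$ and $0<\ee\le\frac12$, we have $|L(x,a,\mu)|\le C_0\Theta$ and
\begin{align*}
|L(x,a,\mu)-L(x',a',\mu)|&\le C_0\Theta\,(|x-x'|+|a-a'|),\\
|L(x,a,(1-\ee)\mu+\ee\delta_{(x',a')})-L(x,a,\mu)|&\le C_0\Theta\,\ee^{\beta_0}.
\end{align*}
The function $g$ satisfies the same three bounds, without the control variables and with $\Theta=1$.
\end{enumerate}

\subsection{Main results}

\begin{theorem}[\emph{Existence for the Nash system}]\label{thm:Nash}
Let $1<q\le2$. There are $\lambda_*>0$ and $C>0$, depending only on $(C_0,T,\nu,q)$, such that the following holds for all $N\ge2$ and $d\ge1$. Under \ref{A1}, \ref{A2}, \ref{FP} and \ref{B1}--\ref{B3} with $\lambda\le\lambda_*$, system \eqref{eq:Nash} has a solution. The feedbacks $\alpha^i=\hat\alpha^i(x,\nabla_1v^1,\dots,\nabla_Nv^N)$ form a Nash equilibrium from every initial point $(t,x)$, and
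\begin{equation}\label{eq:uniform}
|v^i(t,x)|+\EE_{t,x}\int_t^T|\alpha^i(s,X_s)|^{q'}ds\le C,\qquad 1\le i\le N,
\end{equation}
where $X$ follows the equilibrium dynamics. The solution is unique if $L^i$ and $\hat\alpha$ are locally Lipschitz in $\alpha$ and $p$ respectively, uniformly in $x$.
\end{theorem}

When $\lambda=0$, nothing has to be small: the horizon, the terminal costs and the interaction may all be large.

\begin{theorem}[\emph{The maximum principle implies regularity}]\label{thm:general}
Under \ref{S1}--\ref{S3}, system \eqref{eq:sys} has a solution for all $n$, $N$ and $T$. It is unique if $f$ is locally Lipschitz in $(y,z)$, uniformly in $(t,x)$.
\end{theorem}

The results of \cite{K} hold for every $q>1$. The next theorem shows that the $N$-player game behaves differently, and that neither restriction in Theorem \ref{thm:Nash} can be removed.

\begin{theorem}[\emph{Non-existence}]\label{thm:sharp}
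Let $N=2$ and $d=1$, and let $T,\nu>0$ be arbitrary. In each of the following cases, there is a game satisfying \ref{A1}, \ref{A2}, \ref{FP} and \ref{B1}--\ref{B3} for which \eqref{eq:Nash} has no solution:
\begin{enumerate}[a)]
\item $q>2$ is arbitrary and $\lambda=0$;
\item $q=2$ and $\lambda=\frac12$.
\end{enumerate}
\end{theorem}

We now let $N\to\infty$. The players start from independent positions with law $m_0$ and use the equilibrium of Theorem \ref{thm:Nash}. Let $\mu^N_t=\frac1N\sum_i\delta_{(X^i_t,\alpha^i_t)}$, with first marginal $m^N_t$. For two flows $\mu',\mu$ with first marginals $m',m$, the mean field cost of $\mu'$ against $\mu$ is
\[
J(\mu';\mu)=\int_0^T\!\!\int L(x,a,\mu_t)\,d\mu'_t(x,a)\,dt+\int g(x,m_T)\,dm'_T(x).
\]
Fix $R>0$ and $\beta\in(0,1)$. A \emph{test feedback} is a random vector field $\eta_t(x)$ on $\TT^d$, progressively measurable for the filtration of $X$, with $\|\eta_t\|_{C^\beta}\le R$. We let $m^\eta$ solve $\partial_tm-\nu\Delta m+\divo(\eta m)=0$ pathwise, starting from $m_0$, and we set $\mu^\eta_t=(I_d,\eta_t)\#m^\eta_t$.

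\begin{theorem}[\emph{Mean field limit}]\label{thm:limit}
Assume \ref{T} and the assumptions of Theorem \ref{thm:Nash}, with the same $C_0$ for all $N$. There are $C,\gamma>0$, independent of $N$, with the following properties.
\begin{enumerate}[a)]
\item For every $\phi\in C^2(\TT^d)$,
\[
\EE\sup_{t\le T}\Big|\int\phi\,d(m^N_t-m_0)-\int_0^t\!\!\int(\nu\Delta\phi+a\cdot\nabla\phi)\,d\mu^N_s\,ds\Big|\le C\|\phi\|_{C^1}N^{-1/2}.
\]
\item For every test feedback, $\EE J(\mu^N;\mu^N)\le\EE J(\mu^\eta;\mu^N)+CN^{-\gamma}$.
\item Assume moreover that $L$ and $g$ are monotone in the sense of Lasry and Lions, and that
\[
L(x,a',\mu)\ge L(x,a,\mu)+L_a(x,a,\mu)\cdot(a'-a)+C_0^{-1}|a'-a|^{q'}.
\]
Let $(u,m,\mu)$ solve \eqref{eq:MFGC}, with $u\in C^{1,2}$ and with $\alpha^*_t=-H_p(\cdot,\nabla u(t,\cdot),\mu_t)$ a test feedback. Then
\[
\EE\,\frac1N\sum_i\int_0^T|\alpha^i_t-\alpha^*_t(X^i_t)|^{q'}dt\le CN^{-\gamma}.
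\]
\end{enumerate}
\end{theorem}

Parts a) and b) need no monotonicity. They say that the random flow $\mu^N$ satisfies the consistency and optimality conditions of the MFGC, up to a negative power of $N$.

\begin{remark}
Unlike the smallness condition in \cite{K}, the threshold $\lambda_*$ depends on $T$, on $\nu$ and on the size of the terminal costs. We do not know whether this can be avoided. Also, without monotonicity we do not claim that the limits of $\mu^N$ solve \eqref{eq:MFGC}. Even without interactions through controls, they may be random equilibria in the weak sense of \cite{La}.
\end{remark}

\section{Changes of drift and decay of the oscillation}\label{sec:osc}

We set $\sigma(t,\cdot)=\sigma(T,\cdot)$ for $T\le t\le T+1$. A function $w$ on $[0,T+1]\times\RR^n$ is called \emph{regular} if it is $C^{1,2}$ on $[0,T]\times\RR^n$, bounded with bounded derivatives, and $w(t,\cdot)=w(T,\cdot)$ for $t\ge T$. Solutions of \eqref{eq:sysM} are always extended in this way. It\^o's formula applies to regular functions, and differential inequalities are understood for $t\ne T$.

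For $t_0\in[0,T]$, $x_0\in\RR^n$ and $0<r\le1$, let $Q_r=[t_0,t_0+r^2]\times\overline B_r(x_0)$. For a bounded Borel drift $b$, let $\PP^b_{t,x}$ be the law on $[t,T+1]$ of the diffusion with generator $\cA+b\cdot\nabla$ started from $(t,x)$. These laws form a strong Markov family. Let $D$ be a cylinder $Q_r$ or a strip $[t_0,T+1]\times\RR^n$, and let $\tau_D$ be the first time at which $(s,X_s)$ reaches the lateral boundary or the final time of $D$. For a bounded Borel function $\phi\ge0$, we set
\[
\cG^b_D(\phi)=\sup_{(t,x)\in D}\EE^b_{t,x}\int_t^{\tau_D}\phi(s,X_s)\,ds.
\]
We omit $D$ when it is $[0,T+1]\times\RR^n$.

By Girsanov's theorem, the relative entropy of two of these laws is
\begin{equation}\label{eq:Girsanov}
\Ent(\PP^b_{t,x}\,|\,\PP^{b'}_{t,x})=\frac12\,\EE^b_{t,x}\int_t^{T+1}|\sigma^{-1}(b-b')|^2(s,X_s)\,ds.
\end{equation}
For any event $E$, restricting two probabilities to the partition $\{E,E^c\}$ gives $\Ent(\PP|\PP')\ge-\log2-\PP(E)\log\PP'(E)$. Therefore
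\begin{equation}\label{eq:event}
\Ent(\PP|\PP')\le B\ \text{ and }\ \PP(E)\ge\delta\quad\Longrightarrow\quad\PP'(E)\ge e^{-(B+1)/\delta}.
\end{equation}

The first lemma is a Markovian form of the stability of BMO norms under a change of measure \cite{Kaz}. Its constant does not depend on the dimension.

\begin{lemma}\label{lem:compare}
If $\Ent(\PP^b_{t,x}|\PP^{b'}_{t,x})\le B$ for all $(t,x)\in D$, then $\cG^{b'}_D(\phi)\le2e^{2(B+1)}\cG^b_D(\phi)$.
\end{lemma}

\begin{proof}
Take $G>\cG^b_D(\phi)$ and $(t,x)\in D$, and let $I=\int_t^{\tau_D}\phi(s,X_s)ds$. Markov's inequality gives $\PP^b_{t,x}(I<2G)\ge\frac12$. By \eqref{eq:event}, $\PP^{b'}_{t,x}(I<2G)\ge c:=e^{-2(B+1)}$. The strong Markov property, at the first time the integral reaches $2G$, yields
\[
\EE^{b'}_{t,x}I\le2G+(1-c)\,\cG^{b'}_D(\phi).
\]
Since $\cG^{b'}_D(\phi)$ is finite, taking the supremum over $(t,x)$ gives $\cG^{b'}_D(\phi)\le2G/c$.
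\end{proof}

We recall the estimate of Krylov and Safonov \cite{KS}. Let $Q^+_r=[t_0+r^2/2,t_0+r^2]\times\overline B_{r/2}(x_0)$. For $\ee>0$ there is $\delta>0$, depending only on $\ee$, $n$ and the bounds on $\sigma$ and $\sigma^{-1}$, such that
\begin{equation}\label{eq:KS}
\PP^0_{t,x}\big((s,X_s)\in S\text{ for some }s\le\tau_{Q_r}\big)\ge\delta
\end{equation}
for all $(t,x)\in Q_{r/2}$ and all compact sets $S\subset Q_r^+$ with $|S|\ge\ee|Q_r^+|$. For $\cA=\nu\Delta$, this follows by scaling from the positivity of the Dirichlet heat kernel of a ball.

Now let $w_1,\dots,w_K$ be regular functions with $\sum_kw_k=0$, and set
\[
\Omega(r)=\sum_k\sup_{Q_r}w_k.
\]
At each point of $Q_r$, the nonnegative numbers $\sup_{Q_r}w_k-w_k$ add up to $\Omega(r)$. In particular,
\begin{equation}\label{eq:osc}
\osc_{Q_r}w_k\le\Omega(r)\qquad\text{for all }k.
\end{equation}

\begin{lemma}\label{lem:osc}
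Assume that there are bounded Borel drifts $b_k$ and bounded Borel functions $\phi_k\ge0$ such that
\begin{equation}\label{eq:sub}
-\partial_tw_k-\cA w_k-b_k\cdot\nabla w_k\le\phi_k,\qquad \cG^0(|b_k|^2)\le B.
\end{equation}
\begin{enumerate}[(i)]
\item There is $c\in(0,1)$, depending only on $n$, $K$, $B$ and the bounds on $\sigma$ and $\sigma^{-1}$, such that for every cylinder $Q_r$ and every integer $j\ge0$,
\begin{equation}\label{eq:decay}
\Omega(2^{-j}r)\le(1-c)^j\,\Omega(r)+\sum_k\cG^{b_k}_{Q_r}(\phi_k).
\end{equation}
\item Assume moreover that $|w_k|\le C_1$, and that
\begin{equation}\label{eq:source}
\sum_k\cG^{b_k}_{Q_r}(\phi_k)\le\tfrac14\Omega(r)+C_1r^2
\end{equation}
for every cylinder. Then $\osc_{Q_r}w_k\le Cr^\gamma$, where $C,\gamma>0$ depend only on $c$, $K$ and $C_1$.
\end{enumerate}
\end{lemma}

The constant $c$ depends on the dimension, but the coefficient of the last term in \eqref{eq:decay} is $1$. This is why $\lambda_*$ will not depend on $N$.

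\begin{proof}
$(i)$ On $Q_r$, define the Borel functions
\[
h_k(t,x)=\EE^{b_k}_{t,x}\int_t^{\tau_{Q_r}}\phi_k(s,X_s)\,ds\ge0,\qquad\tilde w_k=w_k-h_k.
\]
It\^o's formula, \eqref{eq:sub} and the strong Markov property give
\begin{equation}\label{eq:submean}
\tilde w_k(t,x)\le\EE^{b_k}_{t,x}\,\tilde w_k(\tau,X_\tau)
\end{equation}
for every stopping time $\tau$ with $t\le\tau\le\tau_{Q_r}$. For $\rho\le r$, let $M_k(\rho)=\sup_{Q_\rho}\tilde w_k$ and $\tilde\Omega(\rho)=\sum_kM_k(\rho)$.

Suppose that $\tilde\Omega(\rho)>0$. At each point of $Q_\rho$ we have
\[
\sum_k\big(M_k(\rho)-\tilde w_k\big)=\tilde\Omega(\rho)+\sum_kh_k\ge\tilde\Omega(\rho).
\]
So the $K$ sets $\{\tilde w_k\le M_k(\rho)-\tilde\Omega(\rho)/K\}$ cover $Q^+_\rho$. For some $k$, the $k$-th set contains a compact set $S\subset Q_\rho^+$ with $|S|\ge|Q^+_\rho|/(2K)$.

Let $(t,x)\in Q_{\rho/2}$, and let $\tau$ be the minimum of $\tau_{Q_\rho}$ and the hitting time of $S$. By \eqref{eq:KS}, the event $\{(\tau,X_\tau)\in S\}$ has $\PP^0_{t,x}$-probability at least $\delta$. By \eqref{eq:Girsanov} and \eqref{eq:sub}, $\Ent(\PP^0_{t,x}|\PP^{b_k}_{t,x})\le\frac12\|\sigma^{-1}\|_\infty^2B$. Hence, by \eqref{eq:event}, the same event has $\PP^{b_k}_{t,x}$-probability at least some $\delta'\in(0,1)$, which depends only on the quantities listed in the statement. Now \eqref{eq:submean} gives
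\[
M_k(\rho/2)\le M_k(\rho)-\delta'\,\tilde\Omega(\rho)/K.
\]
The other suprema do not increase, so $\tilde\Omega(\rho/2)\le(1-c)\tilde\Omega(\rho)$ with $c=\delta'/K$.

If instead $\tilde\Omega(\rho)\le0$, then $\tilde\Omega(\rho/2)\le0$. Since $\tilde\Omega(r)\le\Omega(r)$ and $\Omega(r)\ge0$, induction gives $\tilde\Omega(2^{-j}r)\le(1-c)^j\Omega(r)$. Finally $\Omega\le\tilde\Omega+\sum_k\sup h_k$, which proves \eqref{eq:decay}.

$(ii)$ Fix $j\ge1$ with $(1-c)^j\le\frac14$, and let $\vartheta=2^{-j}$. Then $\Omega(\vartheta r)\le\frac12\Omega(r)+C_1r^2$. Iterating from $r=1$ gives $\Omega(\vartheta^l)\le2^{-l}(\Omega(1)+4C_1)$ for all $l\ge0$. Since $\Omega$ is nondecreasing, the conclusion follows from \eqref{eq:osc}, with $\gamma=1/j$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

In this section, $v$ is a solution of \eqref{eq:sysM}. All the constants are independent of $M$.

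\subsection{Estimates for the Nash system which are uniform in $N$}

In this paragraph and the next, $f$ is given by \eqref{eq:f} and $v$ is periodic. We assume $q\le2$, \ref{A1}, \ref{A2}, \ref{FP} and \ref{B1}--\ref{B3}. We define the following functions of $(t,x)$:
\[
\chi=\mathbf 1_{t\le T}\,\chi_M(v,\nabla v),\qquad\alpha=\hat\alpha(x,\nabla_1v^1,\dots,\nabla_Nv^N),\qquad b=\chi\alpha,\qquad\cE=\chi\Lambda(\alpha)^{q'}.
\]
For $t<T$ the system reads
\begin{equation}\label{eq:vi}
-\partial_tv^i-\nu\Delta v^i-b\cdot\nabla v^i=\chi L^i(x,\alpha).
\end{equation}
By \ref{B1} and \ref{B2}, a minimizer of $L^i(x,\cdot,\alpha^{-i})$ has norm at most $\varrho:=C_2(1+\Lambda(\alpha))$, where $C_2$ depends only on $C_0$ and $q$. Using this minimizer as a competitor in \ref{FP}, we get
\[
\alpha^i\cdot\nabla_iv^i+L^i(x,\alpha)\le\varrho\,|\nabla_iv^i|+C_0+2\lambda\Lambda(\alpha)^{q'}.
\]
Let $b_i$ be the drift obtained from $b$ by replacing its $i$-th block with $\chi\varrho\,\nabla_iv^i/|\nabla_iv^i|$, where $0/0=0$. Then, for $t<T$,
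\begin{equation}\label{eq:deviation}
-\partial_tv^i-\nu\Delta v^i-b_i\cdot\nabla v^i\le C_0+2\lambda\cE.
\end{equation}
Only one block has changed and $q'\ge2$. Hence, with $C$ depending only on $C_0$ and $q$,
\begin{equation}\label{eq:bi}
|b_i-b|^2\le C\big(\chi+\chi|\alpha^i|^{q'}+\cE\big).
\end{equation}

\begin{lemma}\label{lem:uniform}
There are $\lambda_*,\Gamma,C>0$, depending only on $(C_0,T,\nu,q)$, such that $2\lambda_*\Gamma C_0\le\frac14$ and, if $\lambda\le\lambda_*$,
\[
\|v^i\|_\infty+\cG^b(\chi|\alpha^i|^{q'})\le C,\qquad\cG^{b_i}_{Q_r}(\cE)\le\Gamma\,\cG^b_{Q_r}(\cE),
\]
for every $i$ and every cylinder $Q_r$.
\end{lemma}

\begin{proof}
Let $C_*=C_0(1+T)$, and let $U(t_0)$ be the maximum of all the $v^i$ on the strip $D=[t_0,T+1]\times\RR^n$. Suppose that $U(t_0)\le C_*+1$. For $t\in[t_0,T]$, It\^o's formula and \eqref{eq:vi} give
\begin{equation}\label{eq:cost}
\EE^b_{t,x}\int_t^T\chi L^i\,ds=v^i(t,x)-\EE^b_{t,x}\,g^i(X_T)\le C_*+1+C_0.
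\end{equation}
We average over $i$ and use \ref{B3}. Then we return to a single $i$ and use \ref{B2}. This yields
\[
\cG^b_D(\cE)\le B_1:=C_0(2C_*+1),\qquad\cG^b_D(\chi|\alpha^i|^{q'})\le(1+2C_0^2)B_1.
\]
By \eqref{eq:Girsanov} and \eqref{eq:bi}, $\Ent(\PP^b_{t,x}|\PP^{b_i}_{t,x})\le B_2$ on $D$, where $B_2$ depends only on $(C_0,T,\nu,q)$. We set
\[
\Gamma=2e^{2(B_2+1)},\qquad\lambda_*=\frac1{8\Gamma B_1}.
\]
Since $B_1\ge C_0$, we have $2\lambda_*\Gamma C_0\le\frac14$. Lemma \ref{lem:compare} gives $\cG^{b_i}_D(\cE)\le\Gamma B_1$. Then \eqref{eq:deviation} and It\^o's formula give
\[
U(t_0)\le C_*+2\lambda\Gamma B_1\le C_*+\tfrac14.
\]
The function $U$ is continuous and $U(T)\le C_0$. It therefore never reaches $C_*+1$, and all these bounds hold with $t_0=0$. The equality in \eqref{eq:cost} and \ref{B2} give $v^i\ge-C_*-2C_0B_1$. The last claim is Lemma \ref{lem:compare} on $Q_r$.
\end{proof}

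\subsection{H\"older estimates for the Nash system}

In the rest of this section, the constants may depend on $N$, on the dimension and on the $C^2$-norm of $g$.

\begin{lemma}\label{lem:holder}
If $\lambda\le\lambda_*$, there are $C,\gamma>0$ such that $\osc_{Q_r}v^i\le Cr^\gamma$ for every $i$ and every cylinder.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:osc} to the $N+1$ functions
\[
w_0=-\frac1N\sum_iv^i,\qquad w_i=\frac{v^i}N\quad(1\le i\le N),
\]
with the drifts $b_0=b$ and $b_1,\dots,b_N$. Let $C_g=C_0+\nu\max_i\|\Delta g^i\|_\infty$. By \eqref{eq:vi} and \ref{B3} for $t<T$, and by the definition of the extension for $t>T$,
\begin{equation}\label{eq:w0}
-\partial_tw_0-\nu\Delta w_0-b\cdot\nabla w_0\le C_g-C_0^{-1}\cE.
\end{equation}
In view of \eqref{eq:deviation}, we may take $\phi_0=C_g$ and $\phi_i=(C_g+2\lambda\cE)/N$.

We have $|b_k|^2\le C(1+\cE)$ for all $k$, and $\cG^b(\cE)\le C$ by Lemma \ref{lem:uniform}. Hence $\Ent(\PP^b_{t,x}|\PP^0_{t,x})\le C$, and Lemma \ref{lem:compare} with $b'=0$ bounds $\cG^0(|b_k|^2)$. This proves \eqref{eq:sub}.

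Next, It\^o's formula up to $\tau_{Q_r}$, together with \eqref{eq:w0} and \eqref{eq:osc}, gives
\[
\cG^b_{Q_r}(\cE)\le C_0\big(\Omega(r)+C_gr^2\big).
\]
By Lemma \ref{lem:uniform}, it follows that
\[
\sum_{k=0}^N\cG^{b_k}_{Q_r}(\phi_k)\le2C_gr^2+2\lambda\Gamma C_0\big(\Omega(r)+C_gr^2\big)\le\tfrac14\Omega(r)+3C_gr^2.
\]
This is \eqref{eq:source}, so Lemma \ref{lem:osc} $(ii)$ applies.
\end{proof}

\subsection{Estimates for general diagonal systems}

Here there is no coercivity, so the energy bound in \eqref{eq:sub} needs a different argument.

\begin{lemma}\label{lem:general}
Under \ref{S1}--\ref{S3}, there are $C,\gamma>0$ such that $\|v\|_\infty\le C$ and $\osc_{Q_r}v^i\le Cr^\gamma$ for every $i$ and every cylinder.
\end{lemma}

\begin{proof}
The right-hand side in \ref{S3} is nonnegative, so $\chi_Mf$ satisfies \ref{S3} as well. Let $w_k=\ell_k\cdot v$. Then $\sum_kw_k=0$, and each $v^i$ is a linear combination of the $w_k$. In particular $|v|\le C\max_kw_k$.

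\emph{First step: a bound on $v$.} For fixed $M$, the functions $v$ and $\nabla v$ are bounded. So the last term in \ref{S3}, evaluated along $v$, is the product of $\nabla w_k$ with a bounded drift. It\^o's formula for the diffusion with this drift gives
\[
w_k(t,x)\le\sup w_k(T,\cdot)+C_0\int_t^T\big(1+\|v(s)\|_\infty\big)ds.
\]
By Gronwall's lemma, $|v|+\max_k|w_k|\le R$, with $R$ independent of $M$.

Let $\xi_k=\sigma^\top\nabla w_k$ and $|\xi|^2=\sum_k|\xi_k|^2$. We have $|\nabla v|\le C|\xi|$ and $|\xi_k|\le1+|\xi_k||\xi|$. Using \ref{S3} for $t<T$ and the bound on $D^2g$ for $t>T$, we find $C_1$ such that
\begin{equation}\label{eq:wk}
-\partial_tw_k-\cA w_k\le C_1\big(1+|\xi_k||\xi|\big).
\end{equation}

\emph{Second step: a bound on $\cG^0(|\xi|^2)$.} For $y\in[-R,R]^K$, set $\Phi_{K+1}=0$ and define, for $k=K,\dots,1$ in this order,
\[
\gamma_k=(2KC_1^2+1)\max_{[-R,R]^K}\prod_{k<l\le K}\Phi_l,\qquad F_k=\gamma_k(y_k+R)^2+\Phi_{k+1},\qquad\Phi_k=e^{F_k}.
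\]
Let $\Phi=\Phi_1$ and $\Pi_k=\Phi_1\cdots\Phi_k$. Then
\begin{equation}\label{eq:Pi}
1\le\Pi_k\le\Pi_K,\qquad\gamma_k\Pi_k\ge(2KC_1^2+1)\Pi_K,\qquad\partial_k\Phi=2\gamma_k(y_k+R)\Pi_k\ge0.
\end{equation}
For a function $G$ of $y$, write $G'=\sum_l\partial_lG\,\xi_l$ and $G''=\sum_{l,m}\partial^2_{lm}G\,\xi_l\cdot\xi_m$. The chain rule gives
\[
F_k'=2\gamma_k(y_k+R)\xi_k+\Phi_{k+1}F'_{k+1},\qquad\Phi_k''=\Phi_k\big(|F_k'|^2+2\gamma_k|\xi_k|^2+\Phi_{k+1}''\big),
\]
where the terms of index $K+1$ are zero. Consequently,
\[
\partial_k\Phi\,\xi_k=\Pi_kF_k'-\Pi_{k+1}F'_{k+1},\qquad\Phi''=\sum_k\Pi_k\big(|F_k'|^2+2\gamma_k|\xi_k|^2\big).
\]
The first identity implies $\sum_k\partial_k\Phi\,|\xi_k|\le2\sum_k\Pi_k|F_k'|$. By Young's inequality and \eqref{eq:Pi},
\begin{align*}
\tfrac12\Phi''-C_1|\xi|\sum_k\partial_k\Phi\,|\xi_k|
&\ge\sum_k\Pi_k\Big(\tfrac12|F_k'|^2-2C_1|\xi||F_k'|+\gamma_k|\xi_k|^2\Big)\\
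&\ge\sum_k\gamma_k\Pi_k|\xi_k|^2-2KC_1^2\,\Pi_K|\xi|^2\ \ge\ |\xi|^2.
\end{align*}
Since $\partial_k\Phi\ge0$, the one-sided inequalities \eqref{eq:wk} suffice to obtain
\[
(\partial_t+\cA)\,\Phi(w)=\sum_k\partial_k\Phi\,(\partial_t+\cA)w_k+\tfrac12\Phi''\ge|\xi|^2-C.
\]
As $\Phi$ is bounded, It\^o's formula gives $\cG^0(|\xi|^2)\le C$.

\emph{Third step: conclusion.} By \eqref{eq:wk} and the second step, \eqref{eq:sub} holds with $b_k=C_1|\xi|\,\sigma\xi_k/|\xi_k|$ and $\phi_k=C_1$. The left-hand side of \eqref{eq:source} is at most $KC_1r^2$, so Lemma \ref{lem:osc} $(ii)$ applies.
\end{proof}

\subsection{Estimates on the gradient}

The passage from H\"older continuity to a gradient bound is classical. We include the short proof.

\begin{lemma}\label{lem:grad}
Under the assumptions of Lemma \ref{lem:holder} or of Lemma \ref{lem:general}, $\|\nabla v\|_\infty\le C$.
\end{lemma}

\begin{proof}
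Let $G=\|\nabla v\|_\infty$, and assume $G\ge1$. In both cases $|\partial_tv+\cA v|\le CG^2$. For the Nash system this follows from \ref{A1}, \ref{FP} and $(q-1)q'=q\le2$. The interior $W^{1,2}_p$ estimate and the Sobolev embedding \cite[Chapters II and IV]{LSU}, rescaled to $Q_r$, give
\[
|\nabla v^i(t_0,x_0)|\le C\Big(r^{-1}\osc_{Q_r}v^i+r\,\|\partial_tv^i+\cA v^i\|_{L^\infty(Q_r)}\Big).
\]
Hence $G\le C(r^{\gamma-1}+rG^2)$ for all $r\le1$, where we may assume $C\ge1$. The choice $r=1/(2CG)$ gives $G\le C'G^{1-\gamma}+G/2$, which bounds $G$.
\end{proof}

\section{Existence, non-existence and the mean field limit}\label{sec:proofs}

\subsection{Solving the approximating system, and proofs of Theorems \ref{thm:Nash} and \ref{thm:general}}

\begin{lemma}\label{lem:existM}
Under the assumptions of Theorem \ref{thm:Nash} or of Theorem \ref{thm:general}, system \eqref{eq:sysM} has a solution for every $M$. In the first case it can be taken periodic.
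\end{lemma}

\begin{proof}
The function $\chi_Mf$ is bounded and H\"older continuous. Let $\mathcal K$ be the set of functions $v$ such that $v$ and $\nabla v$ have $C^{1/4,1/2}([0,T]\times\RR^n)$-norms at most $C_M$. In the first case, we also require $v$ to be periodic. This set is convex, and it is compact for the locally uniform convergence of $(v,\nabla v)$.

For $v\in\mathcal K$, let $\tilde v$ be the bounded solution of
\[
-\partial_t\tilde v-\cA\tilde v=(\chi_Mf)(t,x,v,\nabla v),\qquad\tilde v(T)=g.
\]
The maximum principle and the local $W^{1,2}_p$ estimates \cite[Chapter IV]{LSU} only use the supremum of the right-hand side. They show that $\tilde v\in\mathcal K$ if $C_M$ is large. By the Schauder estimates, the functions $\tilde v$ are bounded in $C^{1+\beta/2,2+\beta}$ for some $\beta>0$. Together with uniqueness for the linear problem, this makes $v\mapsto\tilde v$ continuous. The Schauder--Tychonoff theorem gives a fixed point.
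\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Nash} and \ref{thm:general}]
By Section \ref{sec:apriori}, the solution of Lemma \ref{lem:existM} satisfies $|v|+|\nabla v|\le C$, with $C$ independent of $M$. For $M\ge C$ the cut-off equals $1$, so $v$ solves \eqref{eq:sys}. Estimate \eqref{eq:uniform} is then contained in Lemma \ref{lem:uniform}.

Suppose that player $i$ uses a closed-loop strategy $a_s$, while the others keep their feedbacks. By \eqref{eq:Nash}, the process
\[
v^i(s,X_s)+\int_t^sL^i\big(X_r,a_r,\alpha^{-i}(r,X_r)\big)\,dr
\]
is a submartingale. It is a martingale when $a_s=\alpha^i(s,X_s)$. Hence her cost is at least $v^i(t,x)$, with equality for the feedback $\alpha^i$.

Finally, let $f$ be locally Lipschitz in $(y,z)$, and let $v,\bar v$ be two solutions. By Young's inequality, $h=|v-\bar v|^2$ satisfies
\[
-\partial_th-\cA h\le C|v-\bar v|\big(|v-\bar v|+|\nabla(v-\bar v)|\big)-\sum_i|\sigma^\top\nabla(v^i-\bar v^i)|^2\le C'h.
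\]
Since $h(T)=0$, the maximum principle gives $h=0$. This last argument uses no growth condition on $f$.
\end{proof}

\subsection{Two games without a solution}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
In both examples $f$ is locally Lipschitz in $z$. So a solution, if it exists, is unique and has the symmetries of the problem. We use the reversed time $s=T-t$.

\emph{Proof of a).} Fix $\beta\in(0,1]$ with $\beta<q-2$, and an integer $k\ge1$. Set
\[
y=x^1+kx^2,\qquad\omega(y)=\operatorname{sign}(\sin2\pi y)\,|\sin2\pi y|^\beta,\qquad c(y)=-\frac1k\Big(\frac1q+\omega(y)\Big),
\]
and take
\[
L^1=\frac1{q'}|\alpha^1|^{q'},\qquad L^2=\frac1{q'}|\alpha^2-c(y)\alpha^1|^{q'},\qquad g^1=A\sin2\pi y,\qquad g^2=0.
\]
Then $\hat\alpha^1=-|p^1|^{q-2}p^1$ and $\hat\alpha^2=c\,\hat\alpha^1-|p^2|^{q-2}p^2$. All the assumptions hold with $\lambda=0$. The interaction coefficient $c$ is as small as we wish, and it is smooth if $q>3$ and $\beta=1$.

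Suppose that there is a solution. Since $|f^2|\le C|\nabla v^2|$ along it, the maximum principle gives $v^2=0$. By translation invariance, $v^1=w(s,y)$, where
\[
\partial_sw=\nu(1+k^2)\,\partial^2_{yy}w+\omega(y)|\partial_yw|^q,\qquad w(0,y)=A\sin2\pi y.
\]
The function $-w(s,-y)$ solves the same problem. So $w$ is odd and $1$-periodic, and it vanishes at $y=0$ and $y=\frac12$. We now use the eigenfunction argument for gradient blow-up, as in \cite{So}. The quantity $h(s)=\int_0^{1/2}w(s,y)\sin(2\pi y)\,dy$ satisfies
\[
h'=-4\pi^2\nu(1+k^2)\,h+\int_0^{1/2}(\sin2\pi y)^{1+\beta}|\partial_yw|^q\,dy.
\]
By H\"older's inequality,
\[
|h|\le\int_0^{1/2}|\partial_yw|\le\Big(\int_0^{1/2}(\sin2\pi y)^{1+\beta}|\partial_yw|^q\Big)^{\frac1q}\Big(\int_0^{1/2}(\sin2\pi y)^{-\frac{1+\beta}{q-1}}\Big)^{\frac1{q'}}.
\]
The last integral is finite because $\beta<q-2$. Thus $h'\ge C^{-1}|h|^q-C|h|$, with $C$ independent of $A$, and $h(0)=A/4$. For large $A$, $h$ becomes infinite before $s=T$, a contradiction.

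\emph{Proof of b).} Set $y=x^1+x^2$ and take
\[
L^1=L^2=\tfrac12\big(|\alpha^1|^2+|\alpha^2|^2\big),\qquad g^1=-g^2=2\pi\nu\sin2\pi ky.
\]
The assumptions hold with $\hat\alpha=-p$ and $\lambda=\frac12$. A solution depends only on $(s,y)$. With $p_j=\partial_yv^j$, it satisfies
\[
\partial_sv^j=2\nu\,\partial^2_{yy}v^j-(p_1+p_2)p_j+\tfrac12(p_1^2+p_2^2),\qquad j=1,2.
\]
Then the complex function $Z=-\frac12(v^1+v^2)+\frac{\mathrm i}2(v^1-v^2)$ solves $\partial_sZ=2\nu\,\partial^2_{yy}Z+(\partial_yZ)^2$. This is the integrated form of the complex Burgers equation, whose singularities are the zeros of a caloric function \cite{PS}. Namely, $\psi=e^{Z/2\nu}$ never vanishes and solves
\[
\partial_s\psi=2\nu\,\partial^2_{yy}\psi,\qquad\psi(0,y)=e^{\mathrm i\pi\sin2\pi ky}.
\]
For the global solution of this heat equation, $\psi(s,0)$ is real by symmetry and is a function of $k^2s$. It equals $1$ at $s=0$. As $s\to\infty$, it tends to the mean of $\psi(0,\cdot)$, which is the Bessel value $J_0(\pi)<0$. For large $k$ it therefore vanishes at some $s<T$, a contradiction.
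\end{proof}

\subsection{The mean field limit}\label{subsec:limit}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The constants are now independent of $N$. By It\^o's formula, the expression in a) is the sum of $\int\phi\,d(m^N_0-m_0)$ and of the martingale $\frac{\sqrt{2\nu}}N\sum_i\int_0^t\nabla\phi(X^i_s)\cdot dW^i_s$. So a) follows from the independence of the initial positions and from Doob's inequality. We turn to b).

\emph{First step: the deviations.} Let
\[
\theta^i_t=\frac{\eta_t(X^i_t)-\alpha^i_t}{\sqrt{2\nu}},\qquad\zeta^i_t=\exp\Big(\int_0^t\theta^i_s\cdot dW^i_s-\frac12\int_0^t|\theta^i_s|^2ds\Big),\qquad\rho_t=\frac1N\sum_i\zeta^i_t\,\delta_{X^i_t}.
\]
Under $\zeta^i_T\PP$, player $i$ uses the strategy $\eta_t(X^i_t)$ and the others keep their feedbacks. By \eqref{eq:uniform} and the strong Markov property, for every stopping time $\tau\le T$,
\[
\EE\Big[\int_\tau^T\big(|\theta^i_t|^2+|\alpha^i_t|^{q'}+\Lambda(\alpha_t)^{q'}\big)dt\,\Big|\,\mathcal F_\tau\Big]\le C.
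\]
We use two standard consequences of this BMO bound \cite[Chapter 2 and Theorem 3.1]{Kaz}. By the energy inequalities, each moment of $S^i=1+\int_0^T(|\alpha^i_t|^{q'}+\Lambda(\alpha_t)^{q'})dt$ is bounded. By the reverse H\"older inequality and Doob's inequality, $\EE\sup_t(\zeta^i_t)^p\le C$ for some $p\in(1,2]$ which depends only on the bound.

Write the Nash inequality for the deviation of player $i$. By \ref{T} with $\ee=1/N$, replacing $\mu^i$ by $\mu^N$ on both of its sides makes an error of at most $CN^{-\beta_0}\EE[(1+\zeta^i_T)S^i]\le CN^{-\beta_0}$. Averaging over $i$, we get
\begin{equation}\label{eq:avg}
\EE J(\mu^N;\mu^N)\le\EE\Big[\int_0^T\!\!\int L(x,\eta_t(x),\mu^N_t)\,d\rho_t\,dt+\int g(x,m^N_T)\,d\rho_T\Big]+CN^{-\beta_0}.
\end{equation}
Let $\|\cdot\|_*$ be the norm dual to $C^\beta(\TT^d)$, and let $\kappa_t=\rho_t-m^\eta_t$. By \ref{T}, the two integrands in \eqref{eq:avg} have $C^\beta$-norms at most $C(1+\Lambda(\alpha_t)^{q'})$ and $C$ respectively. So the expectation on the right differs from $\EE J(\mu^\eta;\mu^N)$ by at most $C\,\EE[S^1\sup_t\|\kappa_t\|_*]$. By H\"older's inequality, it remains to prove
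\begin{equation}\label{eq:goal}
\big\|\sup_t\|\kappa_t\|_*\big\|_{L^p}\le CN^{-\gamma}.
\end{equation}

\emph{Second step: proof of \eqref{eq:goal}.} For smooth $\phi$, It\^o's formula gives
\[
d\langle\phi,\kappa_t\rangle=\langle\nu\Delta\phi+\eta_t\cdot\nabla\phi,\kappa_t\rangle\,dt+dM^\phi_t,\qquad dM^\phi_t=\frac1N\sum_i\zeta^i_t\big(\sqrt{2\nu}\,\nabla\phi(X^i_t)+\phi(X^i_t)\theta^i_t\big)\cdot dW^i_t.
\]
The $N$ martingales in this sum are orthogonal, and $p/2\le1$. The Burkholder--Davis--Gundy inequalities therefore give
\[
\EE\sup_t|M^\phi_t|^p\le\frac{C\|\phi\|^p_{C^1}}{N^p}\sum_i\EE\Big[\sup_t(\zeta^i_t)^p+\langle\zeta^i\rangle_T^{p/2}\Big]\le C\|\phi\|_{C^1}^pN^{1-p}.
\]
Let $P_t=e^{\nu t\Delta}$ and $D_t=\kappa_t+\int_0^tP_{t-s}\divo(\eta_s\kappa_s)\,ds$. For $e_k(x)=e^{2\pi\mathrm ik\cdot x}$, $k\in\mathbb Z^d$, variation of constants yields
\[
\langle e_k,D_t\rangle=e^{-4\pi^2\nu|k|^2t}\langle e_k,\kappa_0\rangle+\int_0^te^{-4\pi^2\nu|k|^2(t-s)}\,dM^{e_k}_s.
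\]
An integration by parts bounds the last integral by $2\sup_s|M^{e_k}_s|$. Moreover $\|\langle e_k,\kappa_0\rangle\|_{L^2}\le N^{-1/2}$. Hence
\[
\Xi:=\sum_k(1+|k|)^{-d-2}\sup_t|\langle e_k,D_t\rangle|\qquad\text{satisfies}\qquad\|\Xi\|_{L^p}\le CN^{\frac1p-1}.
\]
Since $\|\nabla P_t\phi\|_\infty\le Ct^{-1/2}\|\phi\|_\infty$, the total variation of $D_t$ is at most $C\bar\zeta$, where $\bar\zeta=1+\frac1N\sum_i\sup_t\zeta^i_t$ is bounded in $L^p$. Splitting a $C^\beta$ test function into its mollification at scale $\ee\le1$ and a remainder, we obtain
\[
\sup_t\|D_t\|_*\le C\big(\ee^{-d-2}\,\Xi+\ee^\beta\bar\zeta\big).
\]
For $\ee$ equal to a small negative power of $N$, the right-hand side has $L^p$-norm at most $CN^{-\gamma}$.

Finally, $\|\eta_s\cdot\nabla P_t\phi\|_{C^\beta}\le Ct^{-1/2}\|\phi\|_{C^\beta}$, so that
\[
\|\kappa_t\|_*\le\|D_t\|_*+C\int_0^t(t-s)^{-1/2}\|\kappa_s\|_*\,ds.
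\]
The singular Gronwall lemma, applied pathwise, gives $\sup_t\|\kappa_t\|_*\le C\sup_t\|D_t\|_*$. This proves \eqref{eq:goal} and b).

\emph{Third step: proof of c).} By \eqref{eq:MFGC} and the convexity assumption,
\[
\partial_tu+\nu\Delta u+a\cdot\nabla u+L(x,a,\mu_t)\ge C_0^{-1}|a-\alpha^*_t(x)|^{q'},
\]
with equality at $a=\alpha^*_t(x)$. In particular $J(\mu;\mu)=\int u(0,\cdot)\,dm_0$. Applying It\^o's formula to each $u(t,X^i_t)$, we get
\[
C_0^{-1}\,\EE\,\frac1N\sum_i\int_0^T|\alpha^i_t-\alpha^*_t(X^i_t)|^{q'}dt\le\EE\big[J(\mu^N;\mu)-J(\mu;\mu)\big].
\]
Monotonicity means that $\int(L(\cdot,\mu')-L(\cdot,\mu))\,d(\mu'-\mu)\ge0$, and likewise for $g$. So the right-hand side is at most $\EE[J(\mu^N;\mu^N)-J(\mu;\mu^N)]$. We conclude by b) with $\eta=\alpha^*$, for which $\mu^\eta=\mu$.
\end{proof}

\section{Applications}\label{sec:appli}

The first four paragraphs treat the $N$-player versions \eqref{eq:sym} of the models in \cite[Section 6]{K}, with $q=2$. We fix $F\in C^1(\TT^d)$ and a terminal cost $g\in C^{2+\beta_0}(\TT^d)$, and we write $\bar a(\mu)=\int a\,d\mu$. In each of these models, \ref{A1}, \ref{B2} and \ref{T} (with $\beta_0\le\frac12$) follow directly from the formula for $L$. The map $\hat\alpha$ is Lipschitz in $p$, so the solutions are unique. Parts a) and b) of Theorem \ref{thm:limit} apply to all of them.

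\subsection{Bertrand--Cournot competition}

Let $L(x,a,\mu)=|a|^2+a\cdot(\mathsf M\bar a(\mu)+c)+F(x)$, with $\mathsf M\in\RR^{d\times d}$ and $c\in\RR^d$. For one resource with degree of competition $\ee>0$, one has $\mathsf M=\ee/(1+\ee)$. Negatively correlated resources give matrices which are not positive semi-definite, and hence non-monotone games.

\begin{proposition}
If $\|\mathsf M\|<1$, then \eqref{eq:Nash} has a unique solution for all $N$ and $T$.
\end{proposition}

\begin{proof}
The best reply $-\frac12(p^i+\mathsf M\bar a(\mu^i)+c)$ is a contraction, so \ref{FP} holds. The choice $a=0$ gives \ref{B1} with $\lambda=0$. Finally, $\frac1N\sum_i|\alpha^i|\Lambda_i\le\Lambda^2$. Hence the quadratic part of $\frac1N\sum_iL^i$ is at least $(1-\|\mathsf M\|)\Lambda^2$, which gives \ref{B3}.
\end{proof}

If $\mathsf M$ is also positive semi-definite, Theorem \ref{thm:limit} c) shows that these equilibria converge at an algebraic rate to the solution of \eqref{eq:MFGC} constructed in \cite{K}.

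\begin{remark}\label{rem:noBF}
The triangular structure of \cite{BF02,XZ,Ja} requires the first nonlinearity to be subquadratic where the gradient of the first unknown vanishes. For $\mathsf M\ne0$, no combination $\ell\cdot v$ with $\ell\ne0$ has this property. Indeed, $f^i=F(x^i)-\frac14|\mathsf M\bar a(\mu^i)+c|^2$ on $\{z^i=0\}$. If $\ell$ has at least two nonzero entries, the constraint $\ell\cdot z=0$ leaves all the $z^j_j$ free. Then $\ell\cdot f=\sum_i\ell^iL^i(x,\alpha)$ with $\alpha$ arbitrary, and this grows quadratically.
\end{remark}

\subsection{Price impact with a bid-ask spread}

Let $d=1$ and $L(x,a,\mu)=\frac12a^2+\tilde\ee\,a\,\Lambda(\mu)-\psi(x)\bar a(\mu)+F(x)$, with $0\le\tilde\ee<\frac12$. The function $\psi\in C^1(\TT)$ is the exposure to the permanent impact.

\begin{proposition}
There is $\delta>0$, independent of $N$, such that \eqref{eq:Nash} has a unique solution for all $N$ whenever $\|\psi\|_\infty\le\delta$.
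\end{proposition}

\begin{proof}
The best reply $-p^i-\tilde\ee\Lambda_i$ is a contraction. The quadratic part of the mean cost is at least $(\frac12-\tilde\ee)\Lambda^2$, so $C_0$ can be chosen uniformly for $\|\psi\|_\infty\le1$. The choice $a=0$ gives \ref{B1} with $\lambda=\|\psi\|_\infty$.
\end{proof}

\subsection{A first-order flocking model}

For a Lipschitz function $\varphi\ge0$ on $\TT^d$, let $Z=\int\varphi(x-x')\,d\mu(x',a')$, $A=\int a'\varphi(x-x')\,d\mu(x',a')$ and
\[
L(x,a,\mu)=\tfrac12|a|^2+\tfrac12|Za-A|^2+F(x).
\]

\begin{proposition}
There is $\delta>0$, independent of $N$, such that \eqref{eq:Nash} has a unique solution for all $N$ whenever $\|\varphi\|_\infty\le\delta$.
\end{proposition}

\begin{proof}
The best reply $(ZA-p^i)/(1+Z^2)$ is a contraction with constant $\|\varphi\|_\infty^2/(1+\|\varphi\|_\infty^2)$. Assumption \ref{B3} is immediate, and $C_0$ can be chosen uniformly for $\|\varphi\|_\infty\le1$. The choice $a=0$ gives \ref{B1} with $\lambda=\frac12\|\varphi\|_\infty^2$.
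\end{proof}

\subsection{A model of crowd motion}

Let $k>0$ be a Lipschitz kernel on $\TT^d\times\TT^d$, not necessarily symmetric. For $0\le\theta\le1$ and $|\tilde\lambda|\le\lambda_0<1$, let
\[
L(x,a,\mu)=\frac\theta2|a-\tilde\lambda V|^2+\frac{1-\theta}2|a|^2+F(x),\qquad V=\frac{\int a'k(x,x')\,d\mu(x',a')}{\int k(x,x')\,d\mu(x',a')}.
\]

\begin{proposition}
There is $\delta>0$, independent of $N$, $\theta$ and $\tilde\lambda$, such that \eqref{eq:Nash} has a unique solution for all $N$ whenever $\theta(1-\theta)\tilde\lambda^2\le\delta$.
\end{proposition}

This covers the three regimes where $\theta$ is close to $0$, $\theta$ is close to $1$, or $\tilde\lambda$ is small.

\begin{proof}
We have $L=\frac12|a-\theta\tilde\lambda V|^2+\frac12\theta(1-\theta)\tilde\lambda^2|V|^2+F$. Moreover $V(x^i,\mu^i)=(\mathsf W\alpha)^i$, where $\mathsf W(x)$ is a stochastic matrix with zero diagonal. Its entries are at most $k_*/(N-1)$, where $k_*=\max k/\min k$. So the best reply $\theta\tilde\lambda(\mathsf W\alpha)^i-p^i$ is a contraction.

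By Jensen's inequality, $|(\mathsf W\alpha)^i|^2\le k_*\Lambda_i(\alpha)^2$. This gives \ref{B1} with $\lambda=\frac12k_*\theta(1-\theta)\tilde\lambda^2$. Finally, if $\alpha'=\alpha-\theta\tilde\lambda\mathsf W\alpha$, then $\alpha=\alpha'+\sum_{j\ge1}(\theta\tilde\lambda\mathsf W)^j\alpha'$, and therefore
\[
\Lambda(\alpha)\le\Big(1+\frac{\sqrt{2k_*}}{1-\lambda_0}\Big)\Lambda(\alpha').
\]
This proves \ref{B3}, with $C_0$ independent of $N$, $\theta$ and $\tilde\lambda$.
\end{proof}

\subsection{Games with a common state, and quadratic backward SDEs}

Theorem \ref{thm:general} requires neither private states nor coercivity. Consider $N$ players who jointly control
\[
dX_t=b(t,X_t,\alpha_t)\,dt+\sigma(t,X_t)\,dW_t
\]
in $\RR^n$, with running costs $L^i(t,x,\alpha)$ and terminal costs $g^i$. Assume \ref{S1}, $|b|\le C(1+|\alpha|)$ and $|L^i|\le C(1+|\alpha|^2)$. Assume also that the static game with costs $b\cdot z^i+L^i$ has an equilibrium $\hat\alpha(t,x,z)$ with $|\hat\alpha|\le C(1+|z|)$. Finally, let $b$, $L^i$ and $\hat\alpha$ be H\"older continuous on the sets where $\alpha$ or $z$ is bounded.

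\begin{proposition}
If $L^i(t,x,0,\alpha^{-i})\le C$ for each $i$ and $\sum_iL^i\ge-C$, then the game has a Nash equilibrium in bounded H\"older feedbacks, for all $n$, $N$ and $T$.
\end{proposition}

\begin{proof}
Let $f^i=b(t,x,\hat\alpha)\cdot z^i+L^i(t,x,\hat\alpha)$. Comparison with the control $0$ gives $f^i\le C+C(1+|z|)|z^i|$. The bound on the total cost gives $-\sum_if^i\le C+C(1+|z|)|\sum_iz^i|$. So \ref{S3} holds for the canonical basis together with $(-1,\dots,-1)$. We apply Theorem \ref{thm:general}, followed by the verification argument in the proof of Theorem \ref{thm:Nash}.
\end{proof}

Finally, assume \ref{S1}--\ref{S3}, and let $dX_t=\sigma(t,X_t)\,dW_t$. By Theorem \ref{thm:general} and It\^o's formula, the bounded processes $Y_t=v(t,X_t)$ and $Z_t=\nabla v(t,X_t)$ solve
\[
Y_t=g(X_T)+\int_t^Tf(s,X_s,Y_s,Z_s)\,ds-\int_t^TZ_s\,\sigma(s,X_s)\,dW_s.
\]
Assumption \ref{S3} is essentially the weak a priori boundedness condition of \cite{XZ}. Thus, for data with the regularity of \ref{S1} and \ref{S2}, this condition alone gives global solutions of Markovian quadratic systems of backward SDEs. The Bensoussan--Frehse condition which accompanies it in \cite{XZ} is not needed.

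\end{document}
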